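\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand\Ham{\operatorname{Diff}_{\rm ham}}
\newcommand\Per{\operatorname{Per}}
\newcommand\Int{\operatorname{int}}
\newcommand\om{\omega}
\newcommand\ep{\varepsilon}

\begin{document}

\title{Isotropic arcs and a $C^0$ counterexample\\ to the Conley conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Hamiltonian homeomorphism with exactly one periodic point on every closed simply connected symplectic manifold of dimension at least six. It is smooth away from this point, and every orbit accumulates there. Hence the Conley conjecture fails for homeomorphisms on manifolds where it is a theorem for diffeomorphisms, such as the quintic threefold. The construction rests on the transitivity of the Hamiltonian group on the level sets of the right momentum map of the ideal fluid dual pair. Applied to arcs, this property turns paths of pseudo-orbits into paths of true orbits, by a modification that each orbit meets only rarely.
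\end{abstract}

\section{Introduction and preliminaries}

The subject of this paper is the periodic orbits of \emph{Hamiltonian homeomorphisms} of a closed symplectic manifold $(S,\om)$, that is, of homeomorphisms which are uniform limits of elements of the Hamiltonian group $\Ham(S)$. We study them through the action of this group on isotropic embeddings.

The Conley conjecture asserts that, on a large class of manifolds, every Hamiltonian diffeomorphism has infinitely many periodic points. It was proved in \cite{FH} for surfaces of positive genus, in \cite{Hi} for tori and in \cite{Gi} for symplectically aspherical manifolds. By \cite{GG}, it holds whenever there is no $A\in\pi_2(S)$ with $\om(A)>0$ and $c_1(A)>0$. On surfaces of positive genus the conclusion remains true for Hamiltonian homeomorphisms \cite{LC}. In dimension at least four, \cite{BHS} gives Hamiltonian homeomorphisms with a single \emph{fixed} point, which disproves the $C^0$ version of the Arnold conjecture. That construction does not control higher periods, and to our knowledge the $C^0$ version of the Conley conjecture has remained open beyond surfaces. We show that it is false.

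\begin{theorem}\label{main}
Let $(S,\om)$ be a closed, connected, simply connected symplectic manifold of dimension $d\ge6$. There are a Hamiltonian homeomorphism $f$ and a fixed point $o$ of $f$ such that
\begin{enumerate}
\item[(i)] $f$ restricts to a symplectic diffeomorphism of $S\setminus\{o\}$;
\item[(ii)] $o$ lies in the closure of every forward orbit and of every backward orbit.
\end{enumerate}
In particular, $o$ is the only periodic point of $f$.
\end{theorem}

A smooth hypersurface of degree at least $n+2$ in $\mathbb{CP}^{n+1}$, $n\ge3$, is simply connected, and its first Chern class is a nonpositive multiple of $[\om]$. Together with \cite{GG} this gives the following.

\begin{corollary}
On such a hypersurface every Hamiltonian diffeomorphism has infinitely many periodic points, while some Hamiltonian homeomorphism has exactly one.
\end{corollary}

Our starting point is the mechanism by which Gay-Balmaz and Vizman \cite{GBV} identify spaces of isotropic volume submanifolds with coadjoint orbits. In the ideal fluid dual pair \cite{MW,GBV0}, the Hamiltonian group is transitive on the connected components of the level sets of the right momentum map. An arc is always isotropic, so only its action remains to be prescribed, and a small coil adjusts the action at will. The Hamiltonian orbit of an arc is therefore $C^0$ dense in its isotopy class. We apply this to one-parameter families of orbit segments.

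\paragraph{Contribution of the paper.}
The proof has three ingredients.
\begin{itemize}
\item A path of pseudo-orbits can be made into a path of true orbits by a modification supported near a two-dimensional set with many disjoint iterates (Proposition \ref{thin}).
\item If enough orbit segments can be deformed into a small ball, then a conjugation makes \emph{every} orbit stay in that ball for a long time, without changing the map outside a prescribed open set (Proposition \ref{capture}).
\item The deformation property can be reproduced inside the small ball (Proposition \ref{step}). The new orbits created on the way are harmless, because connectivity of the space of pseudo-orbits is only needed after stabilization.
\end{itemize}
The coils are a classical device, and finer statements for curves appear in \cite{BO,BHS}. Lemma \ref{marker} is a variant of the topological towers of \cite{BC}, and Lemma \ref{cubes} moves cubes as in \cite{Ka,RS}. The stabilization argument is modelled on the group completion theorem \cite{MS}. None of these results is assumed.

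\paragraph{Plan of the paper.}
The rest of this section fixes conventions. Section \ref{s2} treats arcs. In Section \ref{s3} we formulate the inductive step and deduce Theorem \ref{main} from it. The step is proved in Sections \ref{s4} and \ref{s5}. The appendix contains two lemmas on small balls and cubes.

\paragraph{Conventions.}
From now on $S$ is as in Theorem \ref{main}, with a fixed Riemannian metric. Simply connected sets are understood to be connected. A \emph{ball} is a smoothly embedded closed $d$-ball or its interior. For $O\subset S$ open, $\Ham(O)$ is the group generated by Hamiltonians with compact support in $O$.

A \emph{segment} of length $m$ of a map $f$ is a sequence $(x,f(x),\dots,f^{m-1}(x))$. We call $f\in\Ham(S)$ \emph{nondegenerate} if the fixed points of all its iterates are nondegenerate. The set $\Per_P(f)$ of points of period at most $P$ is then finite. A \emph{modification of $f$ in $U$} is a map $f\circ g$, where $g\in\Ham(S)$ has compact support in the open set $U$. It sends $U$ onto $f(U)$.

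A compact set is \emph{thin} if it lies in a finite union of smooth images of compact manifolds of dimension at most two.

\paragraph{Three standard facts.}
\begin{enumerate}
\item[(F1)] A thin set does not disconnect a connected open set. This follows from transversality.
\item[(F2)] If an open set meets every orbit of $f$, then some relatively compact open subset meets every segment of some length $\ell$. This follows from compactness of $S$.
\item[(F3)] If an open set $O$ meets every orbit of $f$, then $f$ has nondegenerate modifications in $O$ that are arbitrarily $C^\infty$ close to $f$. This is the Kupka--Smale theorem for periodic points \cite{Ro}, whose proof perturbs near a single point of each periodic orbit.
\end{enumerate}

\section{Isotropic arcs and thin modifications}\label{s2}

In this section we specialize the transitivity property of \cite{GBV} to arcs. We then use it to prescribe paths of orbit segments.

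\paragraph{Transitivity.}
The next lemma is a compactly supported form of transitivity on the level sets of the exact right momentum map. Its proof is that of \cite{GBV}, which goes back to \cite{HV,GBV0}.

\begin{lemma}\label{trans}
Let $\gamma_r:[0,1]\to S$, $r\in[0,1]$, be an isotopy of embedded arcs, let $O$ be open, and let $J\subset(0,1)$ be a finite union of disjoint closed intervals. Assume that $\gamma_r(J)\subset O$, that $\gamma_r(s)$ is independent of $r$ for $s$ outside a compact subset of $\Int J$, and that the flux
\[
\int_I\om(\partial_r\gamma_r,\partial_s\gamma_r)\,ds
\]
vanishes for all $r$ and all components $I$ of $J$. Then $\gamma_1=g\circ\gamma_0$ for some $g\in\Ham(O)$.
\end{lemma}

\begin{proof}
The form $\gamma_r^*(\mathbf i_{\partial_r\gamma_r}\om)$ has a primitive supported in $\Int J$. Extend it from the arc to a function $h_r$ with compact support in $O$. The covector field $\mathbf i_{\partial_r\gamma_r}\om-\mathbf dh_r$ along the arc annihilates the tangent line. It is therefore the differential, along the arc, of a function $k_r$ which is linear on the fibers of a tubular neighborhood and is cut off inside $O$. These choices can be made smoothly in $r$. The Hamiltonian vector field of $h_r+k_r$ equals $\partial_r\gamma_r$ along $\gamma_r$.
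\end{proof}

\begin{lemma}\label{dense}
Let $\theta_r$ be a smooth isotopy of $S$ with compact support in $O$ and $\theta_0={\rm id}$. Let $\gamma$ be an embedded arc with end points outside $O$. Then $\theta_1\circ\gamma$ is a uniform limit of arcs $g\circ\gamma$ with $g\in\Ham(O)$.
\end{lemma}

\begin{proof}
For a suitable $J$, the arcs $\gamma_r=\theta_r\circ\gamma$ satisfy all hypotheses of Lemma \ref{trans} except the one on the flux. We correct this on each component $I$ of $J$. Let $A(r)$ be the flux over $I$, integrated from $0$ to $r$.

Choose a short interval $I'\subset\Int I$ and Darboux charts in $O$, depending smoothly on $r$, which meet the arc only in the $q_1$-axis and in which $\gamma_r(s)=(s,0,\dots,0)$ for $s\in I'$. With a bump function $\chi\neq0$ supported in $I'$, insert the coil
\[
q_2=a\chi(s)\cos\lambda s,\qquad p_2=b\chi(s)\sin\lambda s.
\]
For small $a,b$ the new arc is embedded. The symplectic area between it and $\gamma_r$ is $c_\lambda ab$, where $|c_\lambda|\to\infty$ as $\lambda\to\infty$. With the appropriate sign of $c_\lambda$, the flux changes by the derivative of this quantity.

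First keep $r=0$ and $b=0$, and let $a$ grow from $0$ to a small $a_0>0$. Then keep $a=a_0$ and let $r$ run from $0$ to $1$, with $b=-A(r)/(c_\lambda a_0)$. For large $\lambda$ the coil stays small. Both isotopies have zero flux, so Lemma \ref{trans} applies.
\end{proof}

\paragraph{Broken paths.}
A \emph{broken path} for $f$ is a continuous path $s\mapsto(x_0(s),\dots,x_m(s))$, $s\in[0,1]$, together with simply connected open sets $O_i$ and finite unions $J_i\subset(0,1)$ of closed intervals, $0\le i<m$, such that
\begin{itemize}
\item $x_{i+1}(s)=f(x_i(s))$ for $s$ outside a compact subset of $\Int J_i$;
\item $x_i(s)$ and $f^{-1}(x_{i+1}(s))$ lie in $O_i$ for $s\in J_i$.
\end{itemize}

\begin{proposition}\label{thin}
Let $f$ be nondegenerate, and let finitely many broken paths $(x^a_0,\dots,x^a_{m_a})$ with $m_a\le T$ be given. After an arbitrarily small perturbation of these paths, the $x_0^a$ are disjoint embedded arcs, and there are thin sets $\Gamma$ and $\Sigma_i^a\subset O_i^a\cap f^i(\Gamma)$, $0\le i<m_a$, with the following properties.
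\begin{enumerate}
\item[(a)] The sets $f^k(\Gamma)$, $0\le k\le T$, are pairwise disjoint, and $x_i^a$ lies in $f^i(\Gamma)$.
\item[(b)] The sets $\Sigma_i^a$ are pairwise disjoint. The arc $x_i^a$ meets none of them except $\Sigma_i^a$, and its end points lie in none of them.
\item[(c)] Given $\ep>0$ and neighborhoods $N_i^a$ of the $\Sigma_i^a$, there are $g_i^a\in\Ham(N_i^a)$ with disjoint supports such that, for $\tilde f=f\circ\prod g_i^a$ and $i\le m_a$, the arc $\tilde f^i\circ x_0^a$ is $\ep$-close to $x_i^a$ and has the same end points.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit $a$ where possible. Put $y_i=f^{-i}\circ x_i$. The paths $y_i$ and $y_{i+1}$ agree outside $J_i$. On each component of $J_i$ they are homotopic in $f^{-i}(O_i)$, relative to a neighborhood of the ends. Concatenating these homotopies gives a map $y:[0,m]\times[0,1]\to S$ with $y(i,\cdot)=y_i$. For $r\in[i,i+1]$ it sends $J_i$ into $f^{-i}(O_i)$, and it is independent of $r$ outside a compact subset of $\Int J_i$. We smooth $y$, keeping these two properties.

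Next replace $y(r,s)$ by $\rho_s(y(r,s))$, where $\rho_s$ is a generic path of diffeomorphisms close to the identity, chosen independently for each $a$. The two properties are kept. Moreover:
\begin{itemize}
\item each $y(r,\cdot)$ is an embedding;
\item the images $\Gamma_a$ of the maps $y$ are pairwise disjoint;
\item their union $\Gamma$ misses $f^k(\Gamma)$ for $1\le k\le T$.
\end{itemize}
Indeed, each failure is a condition of codimension $d\ge6$ on at most four parameters. The values of $\rho$ at two distinct points $(s,p)$ can be varied independently. If the two points coincide and $k\ge1$, the condition says that $\rho_s(p)$ lies in the finite set $\Per_T(f)$. So the transversality theorem applies.

Redefine $x_i=f^i\circ y(i,\cdot)$, and let $\Sigma_i=f^i\big(y([i,i+1]\times J_i)\big)$. Then (a) and (b) hold.

For (c), shrink the $N_i^a$ so that their closures have the disjointness properties in (b). By isotopy extension, there is an isotopy with compact support in $N_i$ whose final map $\theta_i$ satisfies $f\circ\theta_i\circ x_i=x_{i+1}$. Put $\gamma_0=x_0$. Having defined $\gamma_i$, use Lemma \ref{dense} to choose $g_i\in\Ham(N_i)$ with $g_i\circ\gamma_i$ close to $\theta_i\circ\gamma_i$, and put $\gamma_{i+1}=f\circ g_i\circ\gamma_i$. The accuracy needed at each step depends only on the fixed maps $f$ and $\theta_i$. Hence all $\gamma_i$ can be made as close to $x_i$ as we wish. Then $\gamma_i$ meets no neighborhood other than $N_i$, so $\gamma_i=\tilde f^i\circ x_0$.
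\end{proof}

\section{Admissible triples}\label{s3}

In this section we introduce the property that is reproduced at smaller and smaller scales. We then reduce Theorem \ref{main} to a single inductive step.

\paragraph{Chains and bridges.}
Fix $f\in\Ham(S)$ and an open set $U$. A \emph{chain} is a sequence $(x_1,\dots,x_m)$ such that, for each $i<m$,
\[
x_{i+1}=f(x_i),\qquad\text{or}\qquad x_i\in U\ \text{ and }\ x_{i+1}\in f(U).
\]
It \emph{jumps} at $i$ if $x_{i+1}\ne f(x_i)$. A \emph{deformation} is a continuous path of chains along which $x_i$ and $f^{-1}(x_{i+1})$ stay in a fixed compact subset of $U$ whenever there is a jump at $i$. A \emph{bridge} is a chain with $x_1\in f(U)$ and $x_m\in U$. Bridges can be concatenated, and so can deformations through bridges. None of these notions changes when $f$ is modified in $U$.

Let $V\subset U\cap f(U)$ be an open ball. Every sequence of points of $V$ is a bridge. A bridge is \emph{trivial} if it can be deformed through bridges to such a sequence.

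\paragraph{Pieces and runs.}
The following notions do depend on $f$ inside $U$. A \emph{piece} is a bridge without jumps, hence a segment of $f$. It is \emph{tame} if it can be deformed through pieces to a piece contained in $V$. Tameness is an open condition on the first point and on $f$. A \emph{run} is a segment which is a concatenation of tame pieces. Every run is trivial.

We put
\[
T(L)=5\cdot3^dL,\qquad P(L)=(d+1)\,3^d\,\big(4T(L)+1\big).
\]

\begin{definition}
Let $f\in\Ham(S)$ be nondegenerate and have a fixed point. Let $U$ be a simply connected open set and $V$ an open ball with $\overline V\subset U\cap f(U)$. The triple $(f,U,V)$ is \emph{admissible} if there are integers $N,L\ge1$ such that
\begin{enumerate}
\item[(A1)] every bridge followed by $N$ points of $V$ is trivial;
\item[(A2)] every segment of length $L$ contains a run of length at least $N+2$;
\item[(A3)] every periodic orbit of minimal period $p\le P(L)$ has a segment of length $p$ which is a concatenation of tame pieces of length at most $L$.
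\end{enumerate}
\end{definition}

\begin{proposition}\label{step}
Let $(f,U,V)$ be admissible and let $\ep>0$. There is an admissible triple $(f',U',V')$ such that $f'$ is a modification of $f$ in $U$,
\[
U'\cup f'(U')\subset V,\qquad\text{and}\qquad\operatorname{diam}V'<\ep.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f_0$ be nondegenerate with a fixed point, for instance a generic perturbation of the short time flow of a Morse function. Let $U_0=S$ and let $V_0$ be any open ball. Every sequence is a bridge and every point is a tame piece. Since $S$ is simply connected, the triple is admissible with $N=1$ and $L=3$.

Proposition \ref{step} gives admissible triples $(f_j,U_j,V_j)$ with $\operatorname{diam}V_j\to0$. The sets $\overline V_j$ decrease to a point $o$. For $k\ge j\ge1$, the maps $f_k$ and $f_j$ agree outside $U_j$, and both send $U_j\subset V_{j-1}$ onto $f_j(U_j)\subset V_{j-1}$. Hence the $f_j$ and their inverses converge uniformly. The limit $f$ is a Hamiltonian homeomorphism which fixes $o$ and equals $f_j$ outside $U_j$. This gives (i).

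A segment of $f$ that misses $U_j$ is a segment of $f_j$. Every run meets $U_j$, so (A2) bounds the length of such a segment. This gives (ii).
\end{proof}

\paragraph{Slides.}
Deformations of pieces will be realized by the following conjugations.

\begin{lemma}\label{slide}
Let finitely many open sets $\Omega_j\subset f(U)$ and integers $m_j\ge1$ be given, with $f^{m_j-1}(\Omega_j)\subset U$. Assume that the \emph{floors} $f^i(\Omega_j)$, $0\le i<m_j$, are pairwise disjoint. For $\psi_j\in\Ham(\Omega_j)$ put
\[
\Psi=\prod_j\ \prod_{0\le i<m_j}f^i\circ\psi_j\circ f^{-i}.
\]
Then $\Psi f\Psi^{-1}$ is a modification of $f$ in $U$. It agrees with $f$ on the floors with $i<m_j-1$.
\end{lemma}

\begin{proof}
The map $\Psi$ preserves each floor, and $\Psi f=f\Psi$ on the floors with $i<m_j-1$. If $x$ lies in no floor, then $f(x)$ lies in no floor or in some $\Omega_j$. So $\Psi f\Psi^{-1}$ and $f$ can differ only on the sets $f^{m_j-1}(\operatorname{supp}\psi_j)$ and $f^{-1}(\operatorname{supp}\psi_j)$. These are compact subsets of $U$.
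\end{proof}

\section{Moving every orbit through a ball}\label{s4}

Let $(f,U,V)$ be admissible, and write $T=T(L)$ and $P=P(L)$. In this section we conjugate $f$ so that every orbit has $N+2$ consecutive points in $V$. The short periodic orbits are treated first.

\begin{lemma}\label{short}
There is a modification of $f$ in $U$, conjugate to $f$, whose periodic orbits of period at most $P$ lie in $V$, and whose segments of length $5L$ all contain a run of length at least $N+2$.
\end{lemma}

\begin{proof}
Cut one period of each such orbit into tame pieces as in (A3). Let $z_j$ be their first points and $m_j\le L$ their lengths. Choose an arc $\alpha_j$ of first points of pieces of length $m_j$, from $z_j$ to a point $y_j$ whose piece lies in $V$. By general position we may assume that, for $|k|\le6L$, the arcs $f^k(\alpha_j)$ and $\alpha_{j'}$ meet at most at their initial points, unless $k=0$ and $j=j'$.

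Let $Z$ be the union of the arcs $f^i(\alpha_j)$, $0\le i<m_j$, which are pairwise disjoint. Choose connected neighborhoods $\Omega_j$ of $\alpha_j$ that satisfy the hypotheses of Lemma \ref{slide}.

Consider a segment $\sigma$ of length $5L$. If it has no $L$ consecutive points outside $Z$, then it meets $Z$ among its first $L$ points and among its last $L$ points. By the choice of the arcs, it then lies on one of our periodic orbits. So there are two cases.
\begin{enumerate}
\item[(1)] $\sigma$ lies on one of these periodic orbits. Then every nearby segment contains a concatenation, of length at least $L\ge N+2$, of pieces which start in some $\Omega_j$ and have length $m_j$.
\item[(2)] $\sigma$ has $L$ consecutive points outside $Z$. By (A2) and (F1), every nearby segment contains a run of length at least $N+2$ whose pieces can be deformed into $V$ through pieces missing a fixed neighborhood of $Z$.
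\end{enumerate}
By compactness, finitely many such families cover all segments of length $5L$. Let $N_0$ be a neighborhood of $Z$ missed by all the deformations used in case (2). Choose $\psi_j\in\Ham(\Omega_j)$ with $\psi_j(z_j)=y_j$, supported so close to $\alpha_j$ that the map $\Psi$ of Lemma \ref{slide} is supported in $N_0$.

Put $\tilde f=\Psi f\Psi^{-1}$. Its periodic orbits of period at most $P$ lie in $V$, and its segments are the sequences $\Psi(\sigma)$. In case (2), neither the run nor its deformations are affected. In case (1), $\Psi$ takes each piece starting in $\Omega_j$ to another such piece. By Lemma \ref{slide} all of these are pieces for $\tilde f$, and they are tame because $\Omega_j$ is connected and contains $y_j$.
\end{proof}

\begin{proposition}\label{capture}
There are a modification $f_1$ of $f$ in $U$, conjugate to $f$, and a finite disjoint union $K$ of closed balls, such that $\Int K$ meets every orbit of $f_1$ and
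\[
f_1^i(K)\subset V\qquad\text{for }-N\le i\le1.
\]
\end{proposition}

\begin{proof}
We replace $f$ by the map of Lemma \ref{short}.

\emph{Step 1: runs and paths.} Divide the times $0,\dots,T-1$ into $3^d$ blocks of length $5L$, indexed by \emph{colors}. Let $F$ be the compact set of points $x$ such that $f^i(x)\notin V$ for some $0\le i\le N+1$. It misses $\Per_P(f)$.

For each $x\in F$ and each color, choose a run of length at least $N+2$ of the orbit of $x$ within the block of that color. Suppose that one of its pieces occupies the time interval $I$. By tameness, there is a path from $x$ to the open set
\[
\Lambda_I=\{y: f^t(y)\in V\text{ for all }t\in I\}
\]
inside the open set $E_I$ of points $y$ for which $(f^t(y))_{t\in I}$ is a piece. We take this path to miss $\Per_P(f)$.

Since $F$ is compact, the choices can be made with a uniform margin $\eta>0$. This means that the $\eta$-neighborhood of each path lies in $E_I$ and misses $\Per_P(f)$, and that the $\eta$-ball about its end point lies in $\Lambda_I$.

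\emph{Step 2: disjoint floors.} Take balls $C_z$ and $D_l$ as in Lemma \ref{marker}. We take them so small that each lies in a Darboux chart, that their iterates of order at most $2T$ in absolute value have diameter less than $\eta/4$, and that $f^i(C_z)\subset V$ for $-N\le i\le1$.

Call $D_l$ \emph{far} if it meets $F$, and \emph{near} otherwise. For a far ball $D_l$, pick a point of $D_l\cap F$ and consider its runs and paths. The sets $f^i(D_k)$, $|i|\le T$, are disjoint balls of small diameter. So each path can be led around them within its $\eta/2$-neighborhood. We obtain an arc in $E_I$ from $\partial D_l$ to $\Lambda_I$ which meets these balls only at its initial point and misses all $f^i(C_z)$, $|i|\le2T$. By general position, the first $T$ iterates of all these arcs are pairwise disjoint.

Let $\Omega_{l,I}\subset E_I$ be a small connected neighborhood of the union of $D_l$ and the arc. For fixed $l$ the intervals $I$ are disjoint. Hence the floors
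\[
f^t(\Omega_{l,I}),\qquad t\in I,
\]
are pairwise disjoint. They also miss the sets $f^i(C_z)$ for $-N\le i\le1$, and the sets $f^i(D_k)$ for $D_k$ near and $0\le i\le N+1$.

\emph{Step 3: a set of small volume.} Let $v>0$ be a constant for which Lemma \ref{cubes} holds for all the triples $(\Omega_{l,I},\ \Omega_{l,I}\cap\Lambda_I,\ D_l)$. Let $O$ be the union of the interiors of all balls $C_z$ and $D_l$. By (F2), it meets every segment of some length $\ell$.

The periodic points of $f$ form a null set. By Rokhlin's lemma, there is a set of arbitrarily small volume that meets every orbit, namely the base of a tall tower together with the complement of the tower. Enlarge it to an open set $A$ of volume less than $v/(2\ell+1)$. Then $A^*=\bigcup_{|i|\le\ell}f^i(A)$ has volume less than $v$, and $A^*\cap O$ meets every orbit. By (F2), so does a compact subset $Y$ of $A^*\cap O$.

\emph{Step 4: the conjugation.} In the chart of each far ball $D_l$, take the cubes of a fine grid that meet $Y\cap D_l$, colored as in the appendix. They lie in $A^*\cap\Int D_l$, so their total volume is less than $v$. Let $I$ belong to the run of color $c$. By Lemma \ref{cubes}, some $\psi_{l,I}\in\Ham(\Omega_{l,I})$ moves all the cubes of color $c$ into $\Lambda_I$.

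Let $\Psi$ be the product of the maps $f^t\psi_{l,I}f^{-t}$ over all $l$, $I$ and $t\in I$. By Lemma \ref{slide}, $f_1=\Psi f\Psi^{-1}$ is a modification of $f$ in $U$. If $R$ is a cube of color $c$ and $t$ is a time of the corresponding run, then $\Psi f^t(R)\subset V$. This remains true when we enlarge each cube slightly to a smooth ball, keeping those of equal color disjoint.

Let $K$ be the image under $\Psi$ of the union of the following balls:
\begin{itemize}
\item the balls $C_z$;
\item the balls $f^N(D_k)$ with $D_k$ near;
\item the balls $f^t(R)$, where $R$ is an enlarged cube and $t$ is the last but one time of its run.
\end{itemize}
These balls are disjoint. Their interiors meet every orbit of $f$, because $Y$ does. The inclusions $f_1^i(K)\subset V$ hold by construction.
\end{proof}

\section{Reproducing an admissible triple}\label{s5}

In this section we prove Proposition \ref{step} by two applications of Proposition \ref{thin}. The first one joins the components of $K$ into a single ball.

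\begin{lemma}\label{ball}
There are a nondegenerate modification $h$ of $f$ in $U$, having a fixed point, and an open ball $B$ with $\overline B\subset V\cap h^{-1}(V)$, such that the open set
\[
Q=\{x\in B: h^{-i}(x)\in V\text{ for }1\le i\le N\}
\]
meets every orbit of $h$.
\end{lemma}

\begin{proof}
Take $f_1$ and $K$ from Proposition \ref{capture}, and let $\Int K$ meet every segment of $f_1$ of length $\ell$. Both $V$ and $f_1^{-1}(V)$ are balls in $U$ that contain $K$, and $U\setminus K$ is simply connected.

Join the interior of one component of $K$ to the interior of each other component by a path $\beta$ in $V$ and a path $\beta'$ in $f_1^{-1}(V)$. We choose them to agree until they have left the first ball, to agree again shortly before entering the second, and to miss $K$ in between. Then $(\beta,f_1\circ\beta')$ is a broken path with $O_0=U\setminus K$.

Apply Proposition \ref{thin} with $T=\ell+N+2$. We get disjoint arcs in $V$, close to the $\beta$, and a modification $h$ of $f_1$ in $U\setminus K$ that maps them into $V$. After shortening and slightly perturbing the arcs, they meet $K$ only at their end points, transversally. A small regular neighborhood $B$ of the union of $K$ and the arcs is a ball with $\overline B\subset V\cap h^{-1}(V)$.

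The modification can be supported in an open set whose first $T$ iterates under $f_1$ are disjoint from it. Then the fixed points of $f_1$ are unaffected, and every orbit of $h$ contains a segment of $f_1$ of length $T$. Such a segment meets $\Int K$ after its first $N$ points, and that point lies in $Q$.

Finally we make $h$ nondegenerate by (F3). The other conclusions persist under small perturbations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Take $h$, $B$ and $Q$ from Lemma \ref{ball}. Condition (A1) still holds for $(h,U,V)$. By (F2), choose an open set $Q_0$, with $\overline Q_0\subset Q$, that meets every segment of $h$ of length $\ell$. Let $o$ be a fixed point of $h$. It lies in $Q_0$. Put
\[
N'=3\ell+1,\qquad L'=20\ell,\qquad T=P(L').
\]

\emph{Step 1: broken paths.} An \emph{excursion} is a segment $(z_0,\dots,z_m)$ of $h$ with $1\le m\le\ell$ and $z_0,z_m\in\overline Q_0$. For each $m$, the first points of excursions form a compact set. Cover it by finitely many connected open sets $Y_a\subset Q\cap h^{-m}(Q)$, and write $m_a=m$.

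Pick a segment $(z_0,\dots,z_m)$ with $z_0\in Y_a$. We join it to $(o,\dots,o)$ by a broken path with
\[
O_0=h^{-1}(V),\qquad O_i=U\quad(i\ge1),\qquad x_0(s),\,x_m(s)\in B.
\]
The points $z_1$ and $z_m$ lie in $V$, and so do the $N$ points that precede $z_m$ on the orbit. If $m\le N+2$, then all of $z_1,\dots,z_m$ lie in $V$. Otherwise $(z_2,\dots,z_{m-1})$ is a bridge followed by $N$ points of $V$. By (A1) we can deform it into $V$, keeping $z_0$, $z_1$ and $z_m$ fixed. In both cases we then move $x_1,\dots,x_{m-1}$ to $o$ inside $V$, and $x_0,x_m$ to $o$ inside $B$. Made constant near $s=0$ and $s=1$, this is a broken path as required.

Apply Proposition \ref{thin} to these paths, with the above $T$. After the perturbation, the $a$-th path still starts in $Y_a$ and has $x_0^a,x^a_{m_a}$ in $B$. The point $x_0^a(1)$ lies in the component $Y_a'$ of $o$ in $B\cap h^{-m_a}(B)$. Let $\Sigma$ be the union of all $\Sigma_i^a$, and let $\Sigma^+$ be the union of those with $i\ge1$.

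\emph{Step 2: the new triple.} Choose open neighborhoods $W_1,W_2$ of $\Gamma$ such that $\overline W_1\subset W_2$ and the sets $h^k(W_2)$, $0\le k\le T$, are pairwise disjoint. Put
\[
W_j^*=\bigcup_{0\le i<\ell}h^i(W_j),\qquad j=1,2.
\]
Then $\Sigma\subset W_1^*$ and $o\notin W_2^*$.

The excursions that miss $W_1^*$ form a compact set. By (F1), each of them can be joined to the start of a broken path, through segments which start in the corresponding $Y_a$ and miss $\Sigma$. Likewise, the end of each broken path can be joined to $(o,\dots,o)$ through segments which start in $Y_a'$ and miss $\Sigma$. By compactness, all these \emph{connecting segments} can be taken in a compact subset of $S\setminus\Sigma$, with first and last points in a compact subset of $B\setminus\Sigma$.

Let $C\subset B\setminus\Sigma^+$ be a compact set containing these first and last points, the set $\overline Q_0\setminus W_1^*$, and the arcs $x_0^a$ and $x_{m_a}^a$. The arcs miss $\Sigma^+$ by Proposition \ref{thin}(b). Take a closed ball in $B$ containing $C$. Triangulate it so that the $2$-skeleton misses the thin set $\Sigma^+$, and so finely that no simplex meets both $C$ and $\Sigma^+$. The simplices that miss $\Sigma^+$ form a subcomplex containing $C$ and the whole $2$-skeleton. A small regular neighborhood $U'\subset B$ of this subcomplex is therefore simply connected, contains $C$, and has closure disjoint from $\Sigma^+$.

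Now use Proposition \ref{thin}(c). We take $g_i^a$ supported in $O_i^a\cap h^i(W_1)$, away from all connecting segments, and away from $U'$ if $i\ge1$. We take the approximation so close that
\[
f'=h\circ\prod g_i^a
\]
sends $x_0^a$ into $U'$ after $m_a$ iterations. The map $f'$ is a modification of $f$ in $U$, and it fixes $o$. The maps $g_0^a$ preserve $h^{-1}(V)\supset U'$, and the other $g_i^a$ are the identity on $U'$. Hence $U'\cup f'(U')\subset V$. Let $V'$ be an open ball about $o$, of diameter less than $\ep$, with closure in $U'\cap f'(U')$.

From now on, chains, pieces and runs refer to $(f',U',V')$. If an excursion $(z_0,\dots,z_m)$ misses $W_1^*$, then $(z_1,\dots,z_m)$ is a tame piece. To see this, follow the connecting segments, then the path of segments of $f'$ starting on $x_0^a$, then the connecting segments to $o$. Cutting at the visits to $Q_0$, we obtain the first of two facts.
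\begin{enumerate}
\item[(I)] A segment $(z_0,\dots,z_k)$ of $f'$ that misses $W_1^*$ is a segment of $h$. If $k\ge1$ and $z_0,z_k\in Q_0$, then $z_0,z_k\in U'$, and $(z_1,\dots,z_k)$ is a run made of pieces of length at most $\ell$.
\item[(II)] An orbit of $f'$ meets $W_2^*$ in blocks of $\ell$ consecutive points, separated by at least $T-\ell$ points outside $W_2^*$. Each block lies either inside or outside $\overline{W_1^*}$.
\end{enumerate}
Fact (II) holds because $(f')^k(W_j)=h^k(W_j)$ for $0\le k\le T$ and $j=1,2$.

\emph{Step 3: proof of (A1).} For $y\in S$ write $y_i=(f')^i(y)$. Call $i$ a \emph{stopping time} of $y$ if $y_i\in Q_0\setminus\overline{W_1^*}$ and one of the following holds:
\begin{enumerate}
\item[($\alpha$)] $0\le i<\ell$, and $y_0,\dots,y_{\ell-1}$ all lie outside $\overline{W_1^*}$;
\item[($\beta$)] $2\ell\le i<3\ell$, and one of $y_0,\dots,y_{\ell-1}$ lies in $W_2^*$.
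\end{enumerate}
For fixed $i$ this is an open condition on $y$.

Every point has a stopping time. Indeed, if $y_0,\dots,y_{\ell-1}$ miss $\overline{W_1^*}$, then they form a segment of $h$ and so meet $Q_0$. Otherwise one of them lies in $W_2^*$. By (II), the points $y_{2\ell},\dots,y_{3\ell-1}$ then miss $W_2^*$, and they meet $Q_0$.

If $i<i'$ are stopping times of the same point, then $(y_i,\dots,y_{i'})$ misses $W_1^*$. This is clear when they have the same type. If the types differ, then by (II) exactly one block meets the times $0,\dots,3\ell-1$. By ($\alpha$) this block has a point outside $\overline{W_1^*}$, so all of it lies outside. In every case, (I) shows that $(y_{i+1},\dots,y_{i'})$ is a run.

Let $c$ be a chain of length $m$ with first point in $f'(U')$ and arbitrary last point $y$. For a stopping time $i$ of $y$, form the bridge of length $m+3\ell$
\[
\widehat c=(c,\,y_1,\dots,y_i,\,o,\dots,o).
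\]
A run can be deformed to $(o,\dots,o)$. So the deformation class of the bridge $\widehat c$ does not depend on $i$. Since being a stopping time is an open condition, this class does not change when $c$ is deformed, with its first point in $f'(U')$ and its last point free.

Every such $c$ can be deformed to $(o,\dots,o)$. Suppose that its last jump is at $j$. Move $x_{j+1}$ to $f'(x_j)$ inside the connected set $f'(U')$, and let the later points follow as its iterates. This removes the jump. When no jump is left, move $x_1$ to $o$ in the same way. Thus $\widehat c$ is always trivial.

Now let $b$ be any bridge, and take $c=(b,o)$. The point $o$ has stopping time $0$. Hence $b$ followed by $N'=3\ell+1$ copies of $o$ is trivial. Any $N'$ points of $V'$ can be moved to $o$ inside $V'$, so (A1) follows.

\emph{Step 4: proof of (A2) and (A3).} By (II), a segment of length $L'=20\ell$ contains $9\ell$ consecutive points outside $W_2^*$. The first and last visits of these points to $Q_0$ are at least $7\ell\ge N'+2$ steps apart. So (I) gives (A2). A periodic orbit of period at most $T=P(L')$ misses $W_2^*$. Applying (I) to one period, starting in $Q_0$, gives (A3).

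It remains to make $f'$ nondegenerate. By (A2), the set $U'$ meets every orbit, so (F3) provides a small modification in $U'$. It changes neither $f'(U')$ nor (A1), and (A2) persists by compactness. Near $\Per_T(f')$ we have $f'=h$, so these periodic points are already nondegenerate. They persist, and no new points of period at most $T$ appear. Hence (A3) and the existence of a fixed point persist as well.
\end{proof}

\section{Conclusion}

We have shown that on simply connected manifolds of dimension at least six, all the periodic orbits of a Hamiltonian homeomorphism can be reduced to a single fixed point. The symplectic input is the transitivity of the Hamiltonian group on arcs with prescribed action, together with the transport of small cubes.

Our method leaves three cases undecided. Simple connectivity starts the induction, so nothing is claimed for tori. In dimension four, the two-dimensional sets of Proposition \ref{thin} can no longer be separated from their iterates by general position. Finally, we have not controlled the generating Hamiltonians, so we do not claim that $f$ is a hameomorphism in the stronger sense of \cite{OM}.

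\appendix

\section{Small balls and cubes}

In this appendix we prove the two lemmas used in Proposition \ref{capture}. In a Darboux chart, we give the closed cubes of the grid $\delta\mathbb Z^d$ one of $3^d$ \emph{colors}, according to their position modulo $3\delta$. Cubes of the same color are disjoint.

\begin{lemma}\label{marker}
Let $f$ be nondegenerate, let $T\ge1$, and put $P=(d+1)3^d(4T+1)$. There are arbitrarily small disjoint closed balls $C_z$ about the points $z\in\Per_P(f)$, and finitely many arbitrarily small closed balls $D_l$, such that
\begin{enumerate}
\item[(i)] the sets $f^i(D_l)$, $|i|\le T$, are pairwise disjoint and miss all $f^i(C_z)$, $|i|\le T$;
\item[(ii)] every orbit meets the interior of some $C_z$ or $D_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $C_z$. Cover the complement of smaller balls about the points $z$ by compact sets $R_1,\dots,R_k$. We choose each of them in a Darboux chart, with a neighborhood whose iterates of order $0,\dots,P$ are disjoint.

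Suppose that balls satisfying (i) have been chosen. Let $Y$ be their union, including the $C_z$, and suppose that the orbits through $R_1,\dots,R_{j-1}$ meet $\Int Y$. These conditions are stable under small perturbations of the balls.

After such a perturbation, no segment of length $P$ meets $\partial Y$ more than $d$ times. Indeed, $\partial Y$ misses $\Per_P(f)$, so $d+1$ visits would occur at distinct points of $\partial Y$, which can be perturbed independently. Such points have $(d+1)(d-1)$ parameters and must satisfy $d^2$ equations.

Let $R'$ be the compact set of points of $R_j$ whose orbit misses $\Int Y$. Divide the times $0,\dots,P-1$ into blocks of length $4T+1$, and assign $d+1$ blocks to each color. For each $x\in R'$ and each color, the orbit of $x$ misses $Y$ during some block of that color.

By compactness, for a fine grid, each cube that meets $R'$ has a block of its own color during which all its iterates miss $Y$. Enlarge the cube slightly to a smooth ball, and add to our family its image under $f^\tau$, where $\tau$ is the center of that block. The new balls have the required disjointness from the old ones. Two new balls from different blocks have it by the choice of $R_j$. Two from the same block have it because they have the same color.

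The orbits through $R_j$ now meet the interior of some ball. After $k$ steps we obtain (ii).
\end{proof}

\begin{lemma}\label{cubes}
Let $\Omega$ be a connected open set, $\Omega_0\subset\Omega$ a nonempty open set, and $D\subset\Omega$ a closed ball in a Darboux chart. There is $v>0$ with the following property. For every compact $Y\subset\Int D$ and all small $\delta$, any family of cubes of one color, which meet $Y$ and have total volume less than $v$, is mapped into $\Omega_0$ by an element of $\Ham(\Omega)$.
\end{lemma}

\begin{proof}
Choose a small ball $B\subset\Int D$ and $\theta\in\Ham(\Omega)$ with $\theta(B)\subset\Omega_0$. Put $v=\frac12\,3^{-d}\operatorname{vol}(B)$. Call the cubes of the given color \emph{sites}. For small $\delta$, the ball $B$ contains at least as many sites as there are cubes in the family.

We move the cubes that are not contained in $B$ to empty sites in $B$, one at a time. Translate the cube by $\frac32\delta(1,\dots,1)$, then along coordinate directions in steps of $3\delta$, and finally by $-\frac32\delta(1,\dots,1)$. During this motion it meets no site except the first and the last. For small $\delta$ the route can be chosen in the connected set $\Int D$. Each translation is generated by a linear Hamiltonian, cut off near the swept region, and so it leaves the other cubes fixed. At the end we apply $\theta$.
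\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{BC} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004).
\bibitem{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, A $C^0$ counterexample to the Arnold conjecture, \emph{Invent. Math.} 213 (2018).
\bibitem{BO} L. Buhovsky and E. Opshtein, Some quantitative results in $C^0$ symplectic geometry, \emph{Invent. Math.} 205 (2016).
\bibitem{FH} J. Franks and M.Handel, Periodic points of Hamiltonian surface diffeomorphisms, \emph{Geom. Topol.} 7 (2003).
\bibitem{GBV0} F. Gay-Balmaz and C. Vizman, Dual pairs in fluid dynamics, \emph{Ann. Global Anal. Geom.} 41 (2012).
\bibitem{GBV} F. Gay-Balmaz and C. Vizman, Isotropic submanifolds and coadjoint orbits of the Hamiltonian group, \emph{J. Symplectic Geom.} 17 (2019).
\bibitem{Gi} V. L. Ginzburg, The Conley conjecture, \emph{Ann. of Math.} 172 (2010).
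\bibitem{GG} V. L. Ginzburg and B. Z. G\"urel, Conley conjecture revisited, \emph{Int. Math. Res. Not.} (2019).
\bibitem{HV} S. Haller and C. Vizman, Non-linear Grassmannians as coadjoint orbits, \emph{Math. Ann.} 329 (2004).
\bibitem{Hi} N. Hingston, Subharmonic solutions of Hamiltonian equations on tori, \emph{Ann. of Math.} 170 (2009).
\bibitem{Ka} A. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \emph{Math. USSR Izv.} 7 (1973).
\bibitem{LC} P. Le Calvez, Periodic orbits of Hamiltonian homeomorphisms of surfaces, \emph{Duke Math. J.} 133 (2006).
\bibitem{MW} J. E. Marsden and A. Weinstein, Coadjoint orbits, vortices, and Clebsch variables for incompressible fluids, \emph{Physica D} 7 (1983).
\bibitem{MS} D. McDuff and G. Segal, Homology fibrations and the ``group-completion'' theorem, \emph{Invent. Math.} 31 (1976).
\bibitem{OM} Y.-G. Oh and S. M\"uller, The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology, \emph{J. Symplectic Geom.} 5 (2007).
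\bibitem{Ro} R. C. Robinson, Generic properties of conservative systems, \emph{Amer. J. Math.} 92 (1970).
\bibitem{RS} Yu. B. Rudyak and F. Schlenk, Minimal atlases of closed symplectic manifolds, \emph{Commun. Contemp. Math.} 9 (2007).
\end{thebibliography}
}

\end{document}
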